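\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\hC}{\hat{\mathbb C}}
\newcommand{\DD}{\mathbb D}
\newcommand{\M}{\mathcal M}
\newcommand{\e}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newenvironment{pf}{\noindent{\bf Proof:}}{\hfill$\Box$\medskip}

\begin{document}

\title{Nondegeneracy of constant mean curvature surfaces\\ with small necks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and statement of the results}

This paper concerns the Jacobi operator of complete Alexandrov embedded surfaces in $\RR^3$ with finite topology and nonzero constant mean curvature (CMC). We prove that this operator has no decaying solutions on any surface of genus zero whose necks are small. No symmetry is assumed, and the surface need not come from any known construction. We prove the same, in every genus, for surfaces shaped like those of Kapouleas.

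By the work of Meeks \cite{Me} and Korevaar, Kusner and Solomon \cite{KKS}, each end of such a surface is asymptotic to a Delaunay surface. Kapouleas \cite{K} produced many examples by joining spheres with small necks, and Mazzeo and Pacard \cite{MP} produced others by attaching Delaunay ends to small minimal $k$-noids. Let $\M_{g,k}$ be the space of surfaces of genus $g$ with $k$ ends. A surface is {\it nondegenerate} if no nonzero Jacobi field decays on all its ends. Kusner, Mazzeo and Pollack \cite{KMP} showed that near a nondegenerate surface, $\M_{g,k}$ is a real analytic manifold of dimension $3k$. Nondegeneracy is also the usual hypothesis under which a surface can be used in a further gluing.

This condition has been verified in two kinds of situation. Certain gluing constructions, applied to nondegenerate pieces, give nondegenerate surfaces \cite{MP}, \cite{MPP}, \cite{R}. Indeed one reason for \cite{MP} was that its authors saw no way to check the condition for the surfaces of Kapouleas. Secondly, the surfaces of genus zero whose ends have coplanar axes are symmetric in a plane. They were classified in \cite{GKS1}, \cite{GKS2} and shown to be nondegenerate in \cite{KKR}, \cite{GKKRS}. The corresponding result for minimal $k$-noids is due to Cos\'{\i}n and Ros \cite{CR}. As is pointed out in \cite{GKKRS}, new methods are needed when there is no plane of symmetry.

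It is convenient to work with a condition stronger than nondegeneracy. Call a surface {\it exceptional} if it carries a nonzero Jacobi field which grows at most linearly on one end and decays on all the others. Every degenerate surface is exceptional. Our main result is

\begin{theorem}\label{th:1}
For each $k\ge 2$ there is an $\e_k>0$ with the following property. If $\Sigma\in\M_{0,k}$ has at most three ends of necksize greater than $\e_k$, then $\Sigma$ is not exceptional, and in particular it is nondegenerate.
\end{theorem}

By \cite{KMP}, this whole region of $\M_{0,k}$ consists of smooth points, and the asymptotic Delaunay surfaces of any $k-1$ of the ends define an immersion of it. The number $\e_k$ does not depend on the conformal type, on the directions of the ends or on the ratios of the necksizes. The theorem is a consequence of the fact that exceptional surfaces can only degenerate to other exceptional surfaces.

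\begin{theorem}\label{th:2}
Let $\Sigma_n\in\M_{0,k}$ be exceptional. After translations, suitable conformal parametrizations of a subsequence converge, smoothly away from finitely many points of the sphere, to an exceptional surface in $\M_{0,j}$ with $4\le j\le k$. The axes of its ends are not coplanar.
\end{theorem}

Our last result has no restriction on the genus. Roughly, a sequence of surfaces is {\it of Kapouleas type} if they consist of nearly round spheres joined by nearly catenoidal necks, the interior of each neck opening into the interiors of the spheres. The precise definition is in \S 8. It records only the limiting shape, and this is the shape of the surfaces of \cite{K} and \cite{BK} which are built from embedded Delaunay pieces.

\begin{theorem}\label{th:3}
If $\Sigma_n$ is a sequence of Kapouleas type, of any genus, then $\Sigma_n$ is nondegenerate for all large $n$.
\end{theorem}

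This settles the question raised in \cite{MP} for these surfaces. We do not decide whether every element of $\M_{0,k}$, $k \geq 4$, is nondegenerate, and our proof gives no value for $\e_k$.

Theorems \ref{th:1} and \ref{th:2} are proved by blowing up a Jacobi field where a weighted norm is attained, as in the last section of \cite{MP}. The difficulty is that the limit may be a minimal surface about which nothing has been assumed. We control it with an inequality for the Dirac operator, due in the compact case to Hijazi and Montiel \cite{HM}. In the limit this inequality becomes the nonnegativity of an explicit Hermitian form. That form has a two-dimensional nullspace, and a decaying Jacobi field would enlarge it. Theorem \ref{th:3} rests instead on an exact formula for the index form on fields which translate each sphere and each neck separately.

In \S 2 we collect the known results that we use, and in \S 3 we treat coplanar surfaces. The Dirac inequality is proved in \S 4. In \S 5 we determine the possible limits of a sequence in $\M_{0,k}$, and in \S 6 we study the Jacobi operator on the minimal ones. Theorems \ref{th:1} and \ref{th:2} are proved in \S 7, and Theorem \ref{th:3} in \S 8.

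\section{Notation, conventions and definitions}

The mean curvature $H$ is the sum of the principal curvatures, and $H=1$ on a CMC surface. A proper immersion $f:\Sigma\to\RR^3$ is {\it Alexandrov embedded} if it extends to a proper immersion $F$ of a connected three-manifold $W$ with $\del W=\Sigma$, and the mean curvature vector points into $W$. We give $W$ the flat metric induced by $F$. The outer unit normal is $N$ and the second fundamental form is $A$.

Conformal coordinates $z=x+iy$ are oriented so that $f_x\times f_y=-e^{2\omega}N$, and $\nabla$, $\Delta$ refer to the metric $|dz|^2$. If $\phi\,dz^2$ is the Hopf differential, then $\phi$ is holomorphic and
\begin{equation}\label{eq:gauss}
|\nabla N|^2=\tfrac12 e^{2\omega}+2|\phi|^2e^{-2\omega},\qquad
\Delta\omega=-\tfrac14e^{2\omega}+|\phi|^2e^{-2\omega}.
\end{equation}
Thus $e^{2\omega}$, $|\phi|$ and $|\Delta\omega|$ are all at most $2|\nabla N|^2$. Jacobi fields are the solutions of
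\[
Lu\equiv\Delta u+|\nabla N|^2u=0.
\]
The normal components of Killing fields are Jacobi fields, and in particular $LN=0$.

We use the following known results.

\medskip\noindent
{\bf (A)} (\cite{Me}, \cite{KKS}; see also \cite{GKS1}, \cite[\S 2]{GKKRS}.) Each end of $\Sigma\in\M_{g,k}$ converges exponentially to an embedded Delaunay surface, of neck radius $\e\in(0,1]$. The manifold $W$ is a handlebody with $k$ boundary points removed, and so it is simply connected if $g=0$. Every cycle on $\Sigma$ has a {\it force}. This vector is a line integral of $f$ and $df$, and depends only on the homology class. The force around an end has length $\pi\e(2-\e)$, so $k\ne1$. If the axes of the ends lie in a plane $\{x_3=0\}$, which is always so if $k\le3$, then $\Sigma$ has a reflection $\iota$ in this plane which preserves each end, and $N_3$ vanishes exactly on the fixed curves of $\iota$.

\medskip\noindent
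{\bf (B)} (\cite{KK}; see also \cite{Ku}.) If $\Sigma\in\M_{0,k}$, the preimage in $\Sigma$ of any unit ball of $\RR^3$ has area at most $C(k)$.

\medskip\noindent
{\bf (C)} (\cite{MY}, applied to the preimage of a large ball.) If $W$ is simply connected and $\del W$ has positive mean curvature, each smooth Jordan curve in $\del W$ bounds a properly embedded disc of least area in $W$. Its image lies in the convex hull of the image of the curve.

\medskip\noindent
{\bf (D)} (\cite{KMP}, \cite[\S 4]{MP}.) In isothermal coordinates $(s,\theta)\in\RR\times S^1$ on a Delaunay surface, $|\nabla N|^2$ is a periodic function of $s$ bounded by $2$. Hence the Jacobi fields in the Fourier modes $|j|\ge2$ grow or decay at an exponential rate at least $\sqrt2$. The six Jacobi fields with $|j|\le1$ grow at most linearly. Those with $|j|=1$ come from Killing fields. Those with $j=0$ come from translation along the axis and change of necksize, except on the cylinder, where both are bounded. Fix
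\[
\mu=4/3.
\]
On an end of $\Sigma$, a Jacobi field which is $O(e^{\mu s})$ equals a combination of these six up to an exponentially small error. If the combination vanishes, the field is $O(e^{-\mu s})$.

\medskip
Until \S 8 the genus is zero, so $\Sigma=\hC\setminus\{p_1,\dots,p_k\}$. If $w$ is a coordinate centred at $p_i$, then $s=-\log|w|+O(1)$. Consequently $e^\omega$ and $|\nabla N|$ are comparable to $1/|w|$, and $\phi$ has at most a double pole. By {\it logarithmic cutoffs} we mean functions $\zeta$ which vanish near the punctures, equal $1$ outside shrinking neighbourhoods of them, and satisfy $0\le\zeta\le1$ and $\int|\nabla\zeta|^2\to0$.

The next estimate is a local Gauss--Bonnet inequality, of the kind used by Ilmanen.

\begin{lemma}\label{le:tc}
The integral of $|A|^2$ over the preimage of any unit ball is at most $C(k)$.
\end{lemma}
\begin{pf}
Let $\zeta$ be a cutoff function on $\RR^3$ equal to $1$ on the ball. For almost all $t>0$, the set $\Sigma_t=\{\zeta^2\circ f>t\}$ is a union of compact planar domains. By Fenchel's theorem each boundary curve has $\oint(|k_g|+|A|)\ge2\pi$, so Gauss--Bonnet gives $-\int_{\Sigma_t}K\le\int_{\del\Sigma_t}(2|k_g|+|A|)$. By the coarea formula,
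\[
-\int_\Sigma\zeta^2K\le C\int_{\{\zeta\circ f\neq0\}}(1+\zeta|A|).
\]
Now use $|A|^2=1-2K$ and (B).
\end{pf}

\section{Jacobi fields on coplanar surfaces}

The following is a small extension of the theorem of \cite{GKKRS}. The treatment of odd fields is from \cite{KKR}, and the idea of conjugating an even field to an odd one is from \cite{CR} and \cite{KKR}.

\begin{proposition}\label{pr:cop}
A surface in $\M_{0,k}$, $k\ge2$, whose ends have coplanar axes is not exceptional.
\end{proposition}
\begin{pf}
First let $v$ be a bounded Jacobi field which is odd under $\iota$. By the Hopf lemma $N_3$ vanishes simply, so $v/N_3$ is smooth, and it satisfies $\operatorname{div}(N_3^2\nabla(v/N_3))=0$. With logarithmic cutoffs,
\[
\int\zeta^2N_3^2|\nabla(v/N_3)|^2\le4\int v^2|\nabla\zeta|^2\longrightarrow0.
\]
Hence $v$ is a multiple of $N_3$. Note that $N_3$ does not decay on any end.

Now let $u$ be a Jacobi field which decays at $p_1,\dots,p_{k-1}$ and grows at most linearly at $p_k$. If $v$ comes from a Killing field, Green's formula shows that $\oint(uv_s-vu_s)\,d\theta$ vanishes around $p_k$. By (D), $u$ is therefore exponentially close on this end to a bounded function of $s$ alone. The odd part of $u$ is bounded and decays at $p_1$, so it vanishes. Thus $u$ is even.

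The $\RR^3$-valued form $u*\!dN-N*\!du$ is closed. Its periods around $p_1,\dots,p_{k-1}$ vanish, so it equals $dX$ for some $X:\Sigma\to\RR^3$. If $X$ is chosen to vanish at a fixed point of $\iota$, then its horizontal components are odd and its vertical component is even. Clearly $X$ has limits at $p_1,\dots,p_{k-1}$. It is also bounded at $p_k$, because there $dX$ is bounded and $|\del_s\oint X\,d\theta|=2|\oint Nu_\theta\,d\theta|$ decays exponentially.

We have $d*dX=-2\,du\wedge dN$, which is orthogonal to $N$, and $\langle\nabla X,\nabla N\rangle=0$. Hence $\langle X,N\rangle$ is a Jacobi field. It is bounded and odd, so after subtracting a vertical constant from $X$ we have $\langle X,N\rangle=0$. Differentiating gives $\langle X,dN\rangle=*du$, and then
\[
\langle X,dX\rangle=u*\!\langle X,dN\rangle=-u\,du.
\]
So $u^2+|X|^2$ is constant. The limit of $X$ at $p_1$ is vertical by symmetry, and it vanishes because $\langle X,N\rangle=0$. Therefore $u=0$.
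\end{pf}

\section{The Dirac operator on Alexandrov embedded surfaces}

We recall the spinor representation of surfaces, cf.\ \cite{KS}. For $x\in\RR^3$ let $\hat x=\sum x_j\tau_j$, where the $\tau_j$ are the Pauli matrices. For a column vector $\sigma=(\sigma_1,\sigma_2)^t$ let $\sigma^\perp=(-\bar\sigma_2,\bar\sigma_1)^t$, so that $\sigma^{\perp\perp}=-\sigma$. A star denotes the conjugate transpose. A conformal immersion $f$ determines, locally and up to sign, a $\CC^2$-valued spinor $\sigma\sqrt{dz}$ with
\begin{equation}\label{eq:spin}
\hat f_z=\sigma\sigma^{\perp*},\qquad e^\omega=|\sigma|^2,\qquad
\hat N\sigma=\sigma,\qquad \hat N\sigma^\perp=-\sigma^\perp,
\end{equation}
and it satisfies the Dirac equation
\begin{equation}\label{eq:dirac}
\sigma_{\bar z}=\rho\,\sigma^\perp,\qquad(\sigma^\perp)_z=-\rho\,\sigma,\qquad\rho=\tfrac14H|\sigma|^2.
\end{equation}
Around an embedded Delaunay end the frame $(f_s,f_\theta,N)$ makes one full turn. So $\sigma$ changes sign in the cylindrical coordinate, and is single valued in the coordinate $w$. Hence for $\Sigma\in\M_{0,k}$ the components of $\sigma$ are sections over $\Sigma$ of the spin bundle $S$ of $\hC$. A section $\xi(z)\sqrt{dz}$ of $S$ is regular at $\infty$ when $z\xi(z)$ is.

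\begin{proposition}\label{pr:gap}
If $\Sigma\in\M_{0,k}$ and $\xi$ is a Lipschitz section of $S$ with compact support in $\Sigma$, then
\begin{equation}\label{eq:gap}
\int_\Sigma\left(\rho^{-1}|\xi_{\bar z}|^2-\rho|\xi|^2\right)dx\,dy\ge0.
\end{equation}
\end{proposition}
\begin{pf}
We adapt the proof given in \cite{HM} for compact $W$. For a function $\Phi$ on $W$ whose values are row vectors in $\CC^2$, put $\DD\Phi=\sum(\del_j\Phi)\tau_j$. The exterior derivative of $i\,d\Phi\wedge d\hat F\,\Phi^*$ is $(|\nabla\Phi|^2-|\DD\Phi|^2)\,dV$. Suppose $\Phi$ has compact support, and set $\xi=\Phi\sigma$, $\tilde\xi=\Phi\sigma^\perp$ on $\Sigma$. By Stokes' theorem, (\ref{eq:spin}) and (\ref{eq:dirac}),
\begin{align}
\int_W|\nabla\Phi|^2-|\DD\Phi|^2
&=2\int_\Sigma(\Phi_{\bar z}\hat f_z-\Phi_z\hat f_{\bar z})\Phi^*\,dx\,dy\nonumber\\
&=2\int_\Sigma\left(2\re\big(\xi_{\bar z}\bar{\tilde\xi}\big)-\rho|\tilde\xi|^2-\rho|\xi|^2\right)dx\,dy.\label{eq:reilly}
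\end{align}

We may assume that the given section $\xi$ is smooth. Choose $\Phi_0$ with compact support and $\Phi_0\sigma=\xi$. Let $\mathcal C$ be the space of smooth $\Psi$ with compact support in $W$ and $\Psi\sigma=0$ on $\Sigma$. By (\ref{eq:reilly}), the integral in (\ref{eq:gap}) is at least $-\frac12\|\DD(\Phi_0+\Psi)\|^2_{L^2}$ for every $\Psi\in\mathcal C$. So it suffices to show that $\DD\,\mathcal C$ is dense in $L^2(W)$.

Let $\eta\in L^2(W)$ be orthogonal to $\DD\,\mathcal C$. Then $\eta$ is a weak solution of $\DD\eta=0$ with the adjoint boundary condition $\eta\sigma^\perp=0$. This is a local elliptic boundary condition, so $\eta$ is smooth up to the boundary (\cite[Theorem 7.17]{BB}, \cite[\S 6]{HM}). Apply (\ref{eq:reilly}) to $\zeta\eta$, where $\zeta=\zeta_0(F/R)$ and $\zeta_0$ is a fixed cutoff function on $\RR^3$. This gives
\[
\int_W|\nabla(\zeta\eta)|^2+2\int_\Sigma\rho\,\zeta^2|\eta\sigma|^2\,dx\,dy=\int_W|\nabla\zeta|^2|\eta|^2,
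\]
and the right side tends to zero as $R\to\infty$. Hence $\eta$ is constant and vanishes on $\Sigma$.
\end{pf}

\section{Limits of CMC surfaces of genus zero}

\subsection{Three kinds of limit}

Let $f_n:\Sigma_n\to\RR^3$ be a sequence in $\M_{0,k}$, with the last puncture at $\infty$. Suppose that the punctures converge in $\hC$. Let $P$ be the set of their limits and $\Omega=\hC\setminus P$. We translate the $f_n$ so that they vanish at a fixed point of $\Omega$, and we pass to subsequences without comment.

\begin{lemma}\label{le:tri}
Suppose that $|\nabla N_n|$ is locally uniformly bounded in $\Omega$. Then $N_n$ converges smoothly in $\Omega$ to a map $N$, and one of the following holds.
\begin{itemize}
\item[(i)] $N$ is constant.
\item[(ii)] $f_n$ converges smoothly to a CMC immersion $f$ of $\Omega$.
\item[(iii)] There are $c_n\to0$ such that $f_n/c_n$ converges smoothly to a nonflat minimal immersion $f$ of $\Omega$, whose spinor is meromorphic on $\hC$.
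\end{itemize}
\end{lemma}
\begin{pf}
The $N_n$ are harmonic maps with bounded gradient, so they converge smoothly. Locally $\omega_n$ is bounded above and $\Delta\omega_n$ is bounded. By Harnack's inequality, either $\omega_n$ is locally bounded, which gives (ii), or $\omega_n\to-\infty$ locally uniformly.

Suppose that the latter holds and $N$ is not constant. The $\phi_n$ are rational functions of bounded degree. So there are $c_n>0$ such that $\phi_n/c_n$ converges in $\Omega$ to a rational function $\phi\not\equiv0$. By (\ref{eq:gauss}), $e^{\omega_n}/c_n\to\sqrt2|\phi|/|\nabla N|$ away from the zeros of $\phi$ and $\nabla N$, which are isolated. Since $\Delta\omega_n$ is bounded, the maximum principle bounds $\omega_n-\log c_n$ near these zeros too. Thus $c_n\to0$ and $f_n/c_n$ converges to a minimal immersion. It has finite total curvature by Lemma \ref{le:tc}, so its Gauss map is rational. Its Hopf differential is rational as well, and therefore so are its Weierstrass data.
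\end{pf}

\subsection{Multiplicity one}

\begin{lemma}\label{le:mult}
In cases (ii) and (iii), if $f$ extends across $p\in P$ as a branched immersion, then $p$ is not a branch point. In case (iii), each end of $f$ has multiplicity one.
\end{lemma}
\begin{pf}
Let $m$ be the multiplicity. Dilations of $f$ near $p$ converge to an $m$-fold covering of a punctured plane, which we take to be $\{x_3=0\}\setminus\{0\}$. Push the measures $|A|^2\,d\mathrm{Area}$ of the approximating surfaces forward to $\RR^3$. By Lemma \ref{le:tc} they converge to a locally finite measure, which is finite in case (iii). It therefore gives little mass to small spherical shells, and in case (iii) to large ones.

A diagonal argument now gives dilates of the $\Sigma_n$ whose mean curvatures tend to zero, and whose total curvatures over each compact subset of $\RR^3\setminus\{0\}$ tend to zero. By $\e$-regularity \cite{CS}, $|A|\to0$ uniformly over these sets. These surfaces contain annuli $U_n$ converging to the $m$-fold covering. Write $W_n$ for the manifolds they bound, and $r$ for the distance to the $x_3$-axis.

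Let $\gamma_n\subset U_n$ be the Jordan curve on which $r=1$, and $D_n\subset W_n$ the disc given by (C). On $D_n$ we have $r\le1$ and $x_3=o(1)$. Fix a small $\delta>0$. A shortest path in $W_n$ is $\mathcal C^1$, and its curvature is bounded by that of the parts of $\del W_n$ which it meets \cite{ABB}. So if $y\in D_n$ and $r(y)\ge\delta$, the shortest paths between points of the ball $B(y,\delta/4)\subset W_n$ are nearly straight. On this ball, $F$ shrinks distances by a factor of at most two.

Let $E$ be the set of such $y$ whose distance in $W_n$ from $U_n$ is at most $\delta/20$. For $y\in E$, by moving along $U_n$ we find a point $\pi(y)\in U_n\cap B(y,\delta/4)$ on the same vertical line as $y$. Its distance from $y$ is then $o(1)$. This point is unique. Indeed the outer normals at two such points would be nearly equal and nearly vertical, and the nearly vertical shortest path between the points would leave $W_n$ at one of them. It follows that $E$ is open and closed in $D_n\cap\{r\ge\delta\}$ and that $\pi:E\to U_n$ is continuous. So every loop in $E$ winds around the axis a multiple of $m$ times.

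The set $E$ contains $\gamma_n$. It is not all of $D_n$, because $\gamma_n$ has nonzero winding number. Since $D_n$ is connected, $E$ contains a point with $r=\delta$. The disc $D_n$ is stable and lies in a thin slab. By Schoen's curvature estimate \cite{S}, near this point it contains a graph over a horizontal disc of some universal radius, and we choose $\delta$ to be a quarter of that radius. The part of the graph where $r=\delta$ is a loop in $E$ with winding number one. Hence $m=1$.
\end{pf}

\subsection{The minimal limits}

Consider case (iii). By Lemma \ref{le:mult}, the spinor $\sigma$ of $f$ has no zeros and only simple poles $q_1,\dots,q_\ell\in P$. Here and in \S 6 we use a coordinate $z$ in which $\infty\in\Omega$. Then
\[
\sigma=\sum_{j=1}^\ell\frac{\psi_j}{z-q_j},\qquad\psi_j\in\CC^2\setminus\{0\},
\]
and $\ell\ge2$ since $N$ is not constant. Define the skew-symmetric matrix $\Gamma$ by $\Gamma_{ij}=1/(q_i-q_j)$ for $i\ne j$. The constant term of $\sigma$ at $q_j$ is $(\Gamma\psi)_j$. If we write it as $\alpha\psi_j+\beta\psi_j^\perp$, the residue of $\hat f_z$ is $2\alpha\psi_j\psi_j^{\perp*}-\beta|\psi_j|^2\hat N(q_j)$. Since $f$ has no period, this matrix is Hermitian. Therefore
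\begin{equation}\label{eq:per}
(\Gamma\psi)_j=-\lambda_j\psi_j^\perp,\qquad\lambda_j\in\RR.
\end{equation}
This is a form of the period equations of Kato, Umehara and Yamada \cite{KUY}. The end $q_j$ is catenoidal exactly when $\lambda_j\neq0$, and then $N$ is a local diffeomorphism at $q_j$.

\begin{proposition}\label{pr:Q}
All the $\lambda_j$ are positive, and
\[
Q(c)\equiv\sum_{j=1}^\ell\left(\lambda_j|c_j|^2-\lambda_j^{-1}|(\Gamma c)_j|^2\right)\ge0\qquad\text{for all } c\in\CC^\ell.
\]
\end{proposition}
\begin{pf}
Let $\sigma_n\to\sigma$ be the spinors of the rescaled immersions. They satisfy (\ref{eq:dirac}) with the potentials $\rho=\rho_n$ of the $f_n$, since $\rho$ is unchanged by dilation. Fix small disjoint discs $O_j$ about the $q_j$ whose closures contain no other point of $P$. Given $b,c\in\CC^\ell$, define constant row vectors $\Phi_j$ by $\Phi_j\psi_j=c_j$, $\Phi_j\psi_j^\perp=b_j$. On $O_j$ put
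\[
U=\Phi_j\sigma_n,\qquad V=\Phi_j\sigma_n^\perp,
\]
and put $U=V=0$ elsewhere. Away from the circles $\del O_j$ we have $U_{\bar z}=\rho V$ and $V_z=-\rho U$. Let
\[
h(z)=-\sum_j\frac1{2\pi i}\oint_{\del O_j}\frac{\Phi_j\sigma_n(w)}{w-z}\,dw.
\]
By the Plemelj formula, $\xi=U+h$ is a locally Lipschitz section of $S$ over $\Sigma_n$. For real $\zeta$, a direct computation gives, away from the circles,
\[
\frac{|(\zeta\xi)_{\bar z}|^2}\rho-\rho|\zeta\xi|^2
=\re\,\del_{\bar z}\big(\zeta^2(U+2h)\bar V\big)-\rho\zeta^2|h|^2
+\frac{|\zeta_{\bar z}\xi|^2}\rho-\re\big((\zeta^2)_{\bar z}h\bar V\big).
\]

Fix $n$ and take logarithmic cutoffs for $\zeta$. Near a puncture of $\Sigma_n$, the function $|\xi|^2/\rho$ is bounded and $h\bar V$ is in $L^2$. So the integrals of the last two terms tend to zero, and Proposition \ref{pr:gap} gives
\[
\sum_j\re\frac1{2\pi i}\oint_{\del O_j}(U+2h)\bar V\,dz\ge0,
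\]
with boundary values taken from inside $O_j$.

Now let $n\to\infty$. Then $\xi\to\sum c_j/(z-q_j)$, and in the limit, with $w=z-q_j$,
\[
U=\frac{c_j}w-\lambda_jb_j+O(w),\quad
\bar V=\frac{\bar b_j}w+\lambda_j\bar c_j+O(w),\quad
h=(\Gamma c)_j+\lambda_jb_j+O(w).
\]
Taking residues,
\[
\sum_j\left(\lambda_j|c_j|^2+\lambda_j|b_j|^2+2\re\big(\bar b_j(\Gamma c)_j\big)\right)\ge0.
\]
With $b=0$ this shows that $\lambda_j\ge0$. If $\lambda_j=0$, then varying $b_j$ shows that $(\Gamma c)_j=0$ for all $c$, which is impossible as $\ell\ge2$. Finally take $b_j=-(\Gamma c)_j/\lambda_j$.
\end{pf}

\subsection{An a priori estimate}

We return to coordinates with $p_k=\infty$, and set
\[
d(z)=\min_{i<k}|z-p_i|.
\]
The next lemma is an instance of Alexandrov reflection inside $W$, as used in \cite{KK}.

\begin{lemma}\label{le:cap}
A surface in $\M_{0,k}$, $k\ge2$, contains no embedded strictly convex cap which lies above a horizontal plane, has its boundary in that plane, and has a point where $N_3<0$.
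\end{lemma}
\begin{pf}
Let $t_0$ be the greatest height at which $N_3$ vanishes on the cap. For $t\ge t_0$, let $B_t$ be the solid bounded by the part of the cap above height $t$ and its mirror image in the plane at that height. When $t$ is near the top of the cap, $B_t$ lifts to $W$, and the mirror image meets $\Sigma$ only along its rim. This persists as $t$ decreases, until the mirror image touches $\Sigma$ away from the rim or until $t=t_0$. In either case the interior or boundary maximum principle shows that the mirror image lies in $\Sigma$. Then $\Sigma$ is compact, a contradiction.
\end{pf}

\begin{proposition}\label{pr:grad}
On every surface in $\M_{0,k}$ we have $|\nabla N|\le C(k)/d$.
\end{proposition}
\begin{pf}
On each surface $\sup d|\nabla N|$ is finite. Suppose that it tends to infinity along a sequence. Choose points where half the supremum is attained, and make an affine change of $z$ so that these points are at $0$ and $|\nabla N_n(0)|=1$. Then all the punctures tend to $\infty$, and Lemma \ref{le:tri} applies with $\Omega=\CC$. The limit satisfies $|\nabla N|\le2$ and $|\nabla N(0)|=1$, so we are not in case (i). Case (iii) requires at least two points in $P$.

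In case (ii), $\phi$ is bounded and hence constant. If $\phi\neq0$, then $\rho$ is bounded below on $\CC$ by (\ref{eq:gauss}). Passing to the limit in (\ref{eq:gap}) gives $\int|\xi_{\bar z}|^2\ge c\int|\xi|^2$ for all $\xi\in\mathcal C_0^\infty(\CC)$, which is false. If $\phi=0$, then $f$ maps $\CC$ into a round sphere, with finite area by (B). It is thus a rational map which is unbranched on $\CC$, and so it has degree one. For large $n$ this contradicts Lemma \ref{le:cap}.
\end{pf}

\subsection{The CMC limits}

\begin{proposition}\label{pr:cmc}
Suppose that $P\neq\{\infty\}$ and that case (ii) holds. After its removable singularities are filled in, $f$ is a round sphere or an element of $\M_{0,j}$, $2\le j\le k$.
\end{proposition}
\begin{pf}
Let $p\in P$. If $f$ has finite area near $p$, it is a weak solution of $\Delta f=f_x\times f_y$ across $p$. By Wente's regularity theorem it extends as a branched immersion, and by Lemma \ref{le:mult} as an immersion.

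If the area near $p$ is infinite, we claim that $f\to\infty$ at $p$. By Proposition \ref{pr:grad}, small circles about $p$ have images of bounded length. If the claim fails, a sequence of circles shrinking to $p$ is therefore mapped into a ball $B_R$. By (B), $f$ is unbounded near $p$, so infinitely many of the annuli between these circles reach $\del B_{R+1}$. By the monotonicity formula each of them has a definite amount of area in $B_{R+2}$. This contradicts (B).

Thus $f$ becomes a proper immersion of a sphere with $j\le k$ punctures. If $j=0$ it is round, by Hopf's theorem. Otherwise we must construct $W$.

We first modify $W_n$ at each removable point $p$ in turn. Near $p$ the limit surface is the graph of a function $u$ over a small round disc, with $N$ pointing upwards. For large $n$, the corresponding part of $\Sigma_n$ is a graph near the boundary circle, and the curve over this circle bounds a disc $D_n\subset W_n$ by (C). By Rad\'o's theorem $F(D_n)$ is a minimal graph $v_n$. The $v_n$ converge smoothly to the minimal graph $v$ with the boundary values of $u$. By the maximum principle $v<u$ inside the disc, and the two graphs are transverse along the boundary.

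Cut $W_n$ along $D_n$ and discard the side containing the small disc of $\hC$ about $p$. In its place attach the region between the graphs of $v_n$ and $u_n$, where $u_n$ agrees with $\Sigma_n$ near the circle and $u_n\to u$ smoothly. The new $W_n$ is again simply connected. Its boundary has mean curvature $1+o(1)$ and converges smoothly to $f$ across $p$.

Now let $R>0$. Around each end of $f$ choose a circle such that the convex hull of its image is disjoint from $B_{2R}$. By (C) these circles bound discs in $W_n$, which separate $W_n$. So the ball of radius $R$ in $W_n$ about the base point meets $\del W_n$ only in a fixed compact part of the domain of $f$, where the curvature is bounded. The inward collar of this part of the boundary has width bounded below. Otherwise two sheets of $\del W_n$, with $W_n$ between them, would converge to tangent surfaces with their mean curvature vectors pointing towards each other, which is impossible.

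Hence the pointed manifolds $W_n$, with their immersions, converge smoothly to a complete flat manifold $W$ with an immersion $F$ whose boundary value is $f$. As $H=1$, every point of $W$ is within distance $2$ of $\del W$, so $F$ is proper. Finally $j\ne1$ by (A).
\end{pf}

\section{The Jacobi operator on the limiting $k$-noids}

We keep the notation of \S 5.3, and identify $c\in\CC^\ell$ with the section $\sum c_j/(z-q_j)$ of $S$. In this way $Q$ is a form on the space of all meromorphic sections with at most simple poles at the $q_j$. For a $\CC^2$-valued section we let $Q$ denote the sum over its two components. If such a section has the expansions $\alpha_j/(z-q_j)+\beta_j+O(z-q_j)$, then
\begin{equation}\label{eq:Qvec}
Q=\sum_j\left(\lambda_j|\alpha_j|^2-\lambda_j^{-1}|\beta_j|^2\right).
\end{equation}

\begin{lemma}\label{le:null}
The nullspace of $Q$ is spanned by $\sigma_1$ and $\sigma_2$.
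\end{lemma}
\begin{pf}
By (\ref{eq:per}), $Q(\sigma)=0$. Since $Q\ge0$, both $\sigma_1$ and $\sigma_2$ lie in the nullspace, and they are independent. If the nullspace were larger, it would contain some $c\ne0$ with $c_1=(\Gamma c)_1=0$. Let $\Lambda=\operatorname{diag}(\lambda_j)$. Then $-\bar\Gamma\Lambda^{-1}\Gamma c=\Lambda c$, which means that the vectors
\[
\psi_j'=\big(c_j,\ \lambda_j^{-1}\overline{(\Gamma c)_j}\big)^t
\]
also satisfy (\ref{eq:per}). The section $\sigma'=\sum\psi_j'/(z-q_j)$ is regular and vanishes at $q_1$. So we may apply $Q$ to $h\sigma'$, where $h=1/(z-q_1)$. At $q_1$ we have $\alpha_1=0$. For $j>1$,
\[
\alpha_j=h(q_j)\psi_j',\qquad\beta_j=h'(q_j)\psi_j'-\lambda_jh(q_j)\psi_j'^\perp.
\]
Therefore $Q(h\sigma')\le-\sum_{j>1}\lambda_j^{-1}|h'(q_j)|^2|\psi_j'|^2<0$, contradicting Proposition \ref{pr:Q}.
\end{pf}

\begin{proposition}\label{pr:noid}
Let $f$ be a limit of type (iii), and $p_*\in P$. Suppose that $u$ is a Jacobi field on $\Omega$ which is $O(|w|^{-\mu})$ at $p_*$ and $O(|w|^\mu)$ at the other points of $P$, where $w$ denotes a local coordinate. Then $u=0$.
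\end{proposition}
\begin{pf}
The operator $L$ has smooth coefficients on $\hC$. So $u$ extends smoothly, with $u=\nabla u=0$, to the points of $P$ other than $p_*$. Since $\mu<2$, the distribution $Lu$ has order at most one and is supported at $p_*$. A Jacobi field $v$ which comes from a Killing field or from the dilation is $O(1/|w|)$ at the ends. So the ends other than $p_*$ contribute nothing to Green's formula for $u$ and $v$.

If $p_*$ is not an end, the fields which come from Killing fields realize every $1$-jet at $p_*$. If it is an end, the components of $N$ do so. In both cases Green's formula shows that $Lu=0$ on $\hC$, so $u$ is smooth. When $p_*$ is an end we use two more kinds of field. The field $\langle f,N\rangle$ has a nonzero logarithmic singularity, which gives $u(p_*)=0$. Rotations about axes perpendicular to $N(p_*)$ give fields with singularity $\re(\beta/w)$, for arbitrary $\beta$, so $\nabla u(p_*)=0$. Thus $u=O(|w|^2)$ at every end.

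We now use the conjugate form of \S 3, cf.\ \cite{MR}, written in terms of matrices. Since $Lu=0$ and $L\hat N=0$, there is a smooth $X:\hC\to\mathfrak{su}(2)$ with
\[
X_z=\hat Nu_z-u\hat N_z,\qquad X_{\bar z}=u\hat N_{\bar z}-\hat Nu_{\bar z}.
\]
As $\sigma$ is holomorphic and $\hat N\sigma=\sigma$, we have $\hat N_{\bar z}\sigma=0$. Hence $\sigma'=(u+X)\sigma$ is holomorphic away from the $q_j$. At $q_j$ we have $X=X(q_j)+O(|w|^2)$, and so $\sigma'=X(q_j)\sigma+O(|w|)$. The matrix $X(q_j)$ is a real multiple of a unitary matrix. By (\ref{eq:per}) and (\ref{eq:Qvec}), $Q(\sigma')=0$.

By Proposition \ref{pr:Q} and Lemma \ref{le:null}, $\sigma'=M\sigma$ for a constant matrix $M$. Therefore
\[
u=\frac{\re(\sigma^*M\sigma)}{|\sigma|^2}=a_0+\langle a,N\rangle
\]
with $a_0\in\RR$, $a\in\RR^3$. The equation $Lu=0$ gives $a_0=0$. Finally $a=0$, because $u$ vanishes to second order at $q_1$, where $N$ is a local diffeomorphism.
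\end{pf}

\section{Nondegeneracy in genus zero}

{\bf Proof of Theorem \ref{th:2}:} Let $u_n$ be the Jacobi field which makes $\Sigma_n$ exceptional, and place the distinguished end at $\infty$. By (D), $\sup d_n^{-\mu}|u_n|$ is finite. After an affine change of $z$ and multiplication of $u_n$ by a constant, we may assume that
\[
|u_n|\le d_n^\mu,\qquad d_n(0)=1,\qquad|u_n(0)|\ge\tfrac12.
\]
The limit set $P$ contains $\infty$ and a point of the unit circle, and $0\in\Omega$. By Proposition \ref{pr:grad}, Lemma \ref{le:tri} applies. The $u_n$ converge to a solution $u\not\equiv0$ of $Lu=0$ on $\Omega$ with
\[
|u(z)|\le\operatorname{dist}(z,P\cap\CC)^\mu.
\]

In case (i), $u$ extends to a harmonic function on $\CC$ which is $O(|z|^\mu)$, and so it is affine. It also vanishes to second order at a point, which is a contradiction. Case (iii) is excluded by Proposition \ref{pr:noid}.

Thus case (ii) holds, and $f$ is as in Proposition \ref{pr:cmc}. At a point of $P\cap\CC$, the field $u$ decays exponentially if the point is an end, and otherwise extends with a zero of order at least two. If $\infty$ is an end, $u$ grows at most linearly there, by (D). If it is not, then $u$ is smooth at $\infty$, by pairing with Killing fields as in the proof of Proposition \ref{pr:noid}.

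The limit is not a sphere, since the Jacobi fields $\langle a,N\rangle$ of a sphere have only simple zeros. Hence it is an exceptional element of $\M_{0,j}$. By Proposition \ref{pr:cop} its axes are not coplanar, and by (A), $j\ge4$. \hfill$\Box$

\medskip\noindent
{\bf Proof of Theorem \ref{th:1}:} If the theorem is false, there are exceptional $\Sigma_n\in\M_{0,k}$ on which all but three of the necksizes tend to zero. Consider the limit given by Theorem \ref{th:2}. The force around one of its ends $q$ is nonzero. It is also the limit of the sum of the forces of those ends of $\Sigma_n$ whose punctures converge to $q$. So one of the three remaining punctures converges to $q$. The limit therefore has at most three ends, which is a contradiction. \hfill$\Box$

\section{The nondegeneracy of surfaces of Kapouleas type}

\begin{definition}
A sequence $\Sigma_n$ of noncompact CMC surfaces, each with finite topology and embedded Delaunay ends, is of Kapouleas type if $\Sigma_n$ is divided into compact domains, called beads and links, with the following properties.
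\begin{itemize}
\item[(a)] Each link joins a `spherical' bead to a `catenoidal' bead. It is conformal to $[0,T]\times S^1$, and $T\to\infty$ uniformly over the links as $n\to\infty$.
\item[(b)] Choose any bead in each $\Sigma_n$ and attach the adjacent links to it. After rigid motions, a subsequence converges smoothly on compact sets, the links being parametrized as in (a). For spherical beads the limit is a once covered sphere of radius $2$ with finitely many punctures. For catenoidal beads we first magnify by factors tending to infinity, and the limit is a once covered catenoid with $N$ pointing away from its axis.
\item[(c)] If $R_n\to\infty$, the supremum of $|\nabla N|$ over the parts $[R_n,T-R_n]\times S^1$ of the links tends to zero.
\end{itemize}
\end{definition}

The necksizes need not be comparable to one another. Below, constants and terms $o(1)$ are uniform over all beads and links, as (b) permits. Choose $R_n\to\infty$ so slowly that $R_n=o(T)$ and that the convergence in (b) holds, with error $o(e^{-R_n})$ for $N$, up to distance $R_n+1$ along the links. We remove a portion of length $R_n$ from each end of each link and call what remains a {\it neck}. Set $\eta=e^{-R_n}$. A bar denotes the average over $\theta$.

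On any CMC surface $N\times*dN=\pm\,d(f-N)$, as one sees in a principal frame. Hence on each circle of a link,
\begin{equation}\label{eq:flux}
\oint N\times N_s\,d\theta=0.
\end{equation}

\begin{lemma}\label{le:neck}
Each neck can be parametrized by $[-T_1,T_2]\times S^1$, with $T_1-T_2$ bounded, so that
\[
N=N_0+m(s)\,e(\theta)+o(m)\quad\text{in }\mathcal C^1,\qquad|\bar N_s|\le Cm^2.
\]
Here $m=\alpha\cosh s\le C\eta$ with $\alpha>0$, $N_0$ is a unit vector, and $e(\theta)$ is a unit speed parametrization of the great circle orthogonal to $N_0$.
\end{lemma}
\begin{pf}
Let $s$ increase towards the sphere. At the two ends of the neck, (b) gives $N-\bar N=\eta_\pm e_\pm(\theta)+o(\eta)$, where $\eta_\pm$ are comparable to $\eta$ and $e_\pm$ are great circles. Also $\omega_\theta=o(1)$ there. On the sphere, and on the catenoid because of its orientation, $e_\pm=f_s/|f_s|+o(1)$. Define $\alpha$ and the origin of $s$ by $\alpha e^{T_2}=2\eta_+$, $\alpha e^{T_1}=2\eta_-$.

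Let $G(s)=\max_\theta|\nabla N|$. From (\ref{eq:flux}) and $\langle N,N_s\rangle=0$ we get $|\bar N_s|\le CG^2$. Write $N-\bar N=h+r$, where $h$ is harmonic and $r$ vanishes on the boundary. Then
\[
h=\tfrac12\alpha\left(e^se_++e^{-s}e_-\right)+o(m),
\]
and $|\Delta r|\le CG^2$. Since $\bar r=0$, for any weight $w(s)\ge G^2$ with $|w'|\le2w$ the Green function of the cylinder gives
\[
|r|+|\nabla r|\le C\int e^{-|s-t|}w(t)\,dt.
\]
Put $\tilde m=\eta^{1/3}m^{2/3}$ and $M=\sup G/\tilde m$. With $w=(\sup G)M\tilde m$, condition (c) gives $M\le C+o(1)M$, so $M\le C$. With $w=C\tilde m^2$ we then get $|r|+|\nabla r|\le C\eta m$. Hence $G\le Cm$, and $\bar N=N_0+O(m^2)$ for a unit vector $N_0$.

It remains to compare $e_+$ and $e_-$. Since $|\Delta\omega|\le Cm^2$, the same estimate gives $|\omega_\theta|=o(m/\eta)$. The $s$-derivative of $f_s/|f_s|$ is at most $|\omega_\theta|+|\nabla N|$, whose integral along the neck is $o(1)$. So $e_+=e_-+o(1)$.
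\end{pf}

\noindent
{\bf Proof of Theorem \ref{th:3}:} Define
\[
I(v,w)=\int_{\Sigma_n}\langle\nabla v,\nabla w\rangle-|\nabla N|^2vw,\qquad
\|v\|^2=\int_{\Sigma_n}|\nabla v|^2+|\nabla N|^2v^2.
\]
Both are conformally invariant. The circles $s=0$ divide $\Sigma_n$ into {\it cells}, one for each bead $B$. At distance $t$ from the bead along a link, within the cell, we have $|\nabla N|\le Ce^{-t}$ and
\begin{equation}\label{eq:trace}
\oint v^2\,d\theta\le C(1+t)\|v\|^2_{\rm cell}.
\end{equation}
Thus no part of $\int|\nabla N|^2v^2$ is lost in the limit (b). The Gauss map identifies either limit with the round sphere, on which the eigenvalues of $-|\nabla N|^{-2}\Delta$ are $0,1,1,1,3,\dots$. Suppose that $v$ is orthogonal to $1,N_1,N_2,N_3$ on every cell, for the weight $|\nabla N|^2$. It follows that for large $n$, $\int|\nabla v|^2\ge2\int|\nabla N|^2v^2$, and so
\begin{equation}\label{eq:pos}
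I(v,v)\ge\tfrac13\|v\|^2.
\end{equation}

Given square summable families $y_B\in\RR$ and $a_B\in\RR^3$, we define functions $y$ and $a$ on $\Sigma_n$. On the component of the complement of the necks which contains $B$, they equal $y_B$ and $a_B$. On a neck, $y$ is affine in $s$. If $b$ is the jump of $a$ across the neck, decompose $b=b_0+b_1$ with $b_0\parallel N_0$ and $b_1\perp N_0$, and let $a$ be the function of $s$ with
\[
a'=\frac{b_0}{T_1+T_2}+\frac{\kappa\,b_1}{\cosh^2s},\qquad\kappa=(\tanh T_1+\tanh T_2)^{-1}.
\]
Put $u_a=\langle a,N\rangle$. Since the necks are long,
\begin{equation}\label{eq:neg}
I(y,y)\le-c\sum y_B^2.
\end{equation}

Integrating by parts and using $LN=0$, we find for any $w$ of finite norm that
\begin{equation}\label{eq:Ia}
I(u_a,w)=\sum_{\rm necks}\int\left(\langle a',N\rangle w_s-\langle a',N_s\rangle w\right)ds\,d\theta.
\end{equation}
When $w=u_a$, the terms containing $a$ itself integrate to zero over each circle, by (\ref{eq:flux}). This leaves the exact formula
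\[
I(u_a,u_a)=\sum_{\rm necks}\int\langle a',N\rangle^2\,ds\,d\theta.
\]
By Lemma \ref{le:neck}, the term mixing $b_0$ and $b_1$ is $O(\alpha|b_0||b_1|/T)$. Hence
\begin{equation}\label{eq:E}
I(u_a,u_a)\ge c\,\mathcal E,\qquad\mathcal E\equiv\sum_{\rm necks}\left(T^{-1}|b_0|^2+\alpha^2|b_1|^2\right).
\end{equation}

We claim that for every $v$ of finite norm,
\begin{equation}\label{eq:cross}
|I(u_a,v)|\le o(1)\,\mathcal E^{1/2}\|v\|.
\end{equation}
Consider one neck in (\ref{eq:Ia}), with norms taken over the two adjacent cells. Integrate the part containing $b_0$ by parts. By (\ref{eq:trace}) it is at most $C|b_0|T^{-1}R_n^{1/2}\|v\|$, which is $o(T^{-1/2})|b_0|\,\|v\|$. In the part containing $b_1$, the principal term of Lemma \ref{le:neck} contributes
\[
\kappa\alpha\int\langle b_1,e(\theta)\rangle\,\del_s\Big(\frac v{\cosh s}\Big)\,ds\,d\theta=o(\alpha)|b_1|\,\|v\|.
\]
The error $o(m)$ also contributes $o(\alpha)|b_1|\,\|v\|$ when it is paired with $v_s$ or with $v-\bar v$. What remains is the pairing of $\bar N_s$ with $\bar v$. This is at most $C\alpha^2T^{3/2}|b_1|\,\|v\|$, and $\alpha\le Ce^{-T/2}$. Summing over the necks gives (\ref{eq:cross}).

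Now let $u$ be a Jacobi field on $\Sigma_n$ which decays on every end, so that $\|u\|<\infty$ by (D). Consider the map which sends $(y_B,a_B)$ to the weighted inner products of $y+u_a$ with $1,N_1,N_2,N_3$ on the cells. As an operator on $\ell^2$, it is within $o(1)$ of the map $(y_B,a_B)\mapsto8\pi(y_B,a_B/3)$. For large $n$ we may therefore write $u=u_a+y+v$, with $v$ as in (\ref{eq:pos}). Testing $Lu=0$ against $u_a-y+v$ gives
\[
0=I(u_a,u_a)+2I(u_a,v)+I(v,v)-I(y,y)\ge c\left(\mathcal E+\|v\|^2+\sum y_B^2\right),
\]
by (\ref{eq:pos}), (\ref{eq:neg}), (\ref{eq:E}) and (\ref{eq:cross}). Thus $v=y=0$ and all the $a_B$ are equal. There are infinitely many beads and the $a_B$ are square summable, so $u=0$. \hfill$\Box$

\end{document}
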